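\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\F{\mathcal F}
\newcommand\HH{\mathcal H}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\om{\omega}
\newcommand\de{\delta}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\tp{{\mathsf t}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\begin{document}

\title[Nonintersecting walks in an arbitrary environment]
{Infinitely many nonintersecting walks in an arbitrary environment:
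classification by a complex Fermi level}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A Jacobi matrix $H$ on $\Z$ determines a local resampling rule, or Gibbs
property, for infinite systems of nonintersecting walks in continuous time. We
classify the tempered Gibbs measures for every bounded $H$ whose off-diagonal
entries stay away from zero. No periodicity, ergodicity, or exact solvability is
required of $H$, and no symmetry is required of the measure.

The extremal measures are stationary time-dependent determinantal processes.
Those without current correspond to the spectral projections of $H$ on
half-lines. Those with current correspond bijectively to the nonreal complex
numbers $E$, and their kernels are explicit integrals of the resolvent of $H$.
The same list contains every extremal stationary Gibbs measure, with no growth
assumption. We also identify the reversible extremal stationary measures for
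Jacobi matrices of linear growth, a class that includes the operators behind the
z-measures.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sect1}

We begin with the question and the definitions needed to answer it. The main
results are Theorems \ref{thmA}, \ref{thmB}, and \ref{thmC}. They are followed
by an outline of the method and a discussion of earlier work.

\subsection{Preliminaries: determinantal processes related to Jacobi matrices}

By a \emph{Jacobi matrix} we mean a real tridiagonal matrix $H$ of format
$\Z\times\Z$ with
$$
H_{xx}=b_x,\qquad H_{x,x+1}=H_{x+1,x}=-a_x,\qquad a_x>0.
$$
Suppose that $H$ is essentially self-adjoint. A \emph{Fermi projection} is a
spectral projection $\Pi$ of $H$ on a half-line $(-\infty,\mu)$ or
$(-\infty,\mu]$, where $\mu\in\R$ is called the \emph{Fermi level}. It gives a
space-time kernel
\begin{equation}\label{eq:fermi}
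K_\Pi(s,x;t,y)=\big[e^{-(t-s)H}(\Pi-\one_{t>s})\big]_{xy}.
\end{equation}

Many time-dependent determinantal processes with infinitely many particles have
kernels of this form, for special matrices $H$; see Pr\"ahofer--Spohn \cite{PS}
and Borodin--Olshanski \cite{BO06}. For example, the dynamics on the Thoma cone
is obtained in \cite{BO13} from Markov chains $X^{(z,z')}_r$ on Young diagrams.
If a diagram $\nu$ is encoded by the particles $\nu_i-i$, these chains
correspond to
\begin{equation}\label{eq:z}
a_x=\sqrt{r(r+1)(z+x+1)(z'+x+1)},\qquad b_x=(2r+1)x.
\end{equation}

The jump rates of such processes depend on all the particles. In space-time,
however, the interaction is local: the trajectories are walks with weights given
by $H$, conditioned not to meet. We ask the converse question. Given $H$, what
are \emph{all} the infinite systems with this local structure, and must they be
determinantal? We answer it for all matrices subject to the following condition.

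\begin{condition}\label{cond}
$0<\inf a_x\le\sup a_x<\infty$ and $\sup|b_x|<\infty$.
\end{condition}

This covers periodic and almost periodic matrices and every realization of a
bounded random potential. After symmetrization, it also covers every
nearest-neighbor random walk on $\Z$ whose rates are bounded above and below.

\subsection{Gibbs measures}

A \emph{history} is a function $\xi_x(t)\in\{0,1\}$ of $x\in\Z$ and $t\in\R$,
right-continuous in $t$, which changes only by \emph{jumps} of a particle to an
empty neighboring site. We require that jumps are locally finite in $\Z\times\R$
and occur at distinct times. The pair $\{x,x+1\}$ is called \emph{bond} $x$.

A \emph{box} is a set $\La=I\times(s,t)$, where $I\subset\Z$ is a finite
interval. Its \emph{inner jumps} are those that occur during $(s,t)$ and have
both ends in $I$. Let $\F_\La$ be the $\sigma$-algebra generated by all the other
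jumps and by the values of $\xi$ off $\La$.

\begin{definition}
A probability measure $P$ on histories is a \emph{Gibbs measure} for $H$ if, for
every box, the conditional law given $\F_\La$ has density proportional to
\begin{equation}\label{eq:gibbs}
\prod_{\text{inner jumps}}a_{\text{bond of the jump}}\cdot
\exp\Big(-\int_s^t\sum_{x\in I}b_x\xi_x(u)\,du\Big).
\end{equation}
The reference measure is the Lebesgue measure on the times of the inner jumps,
summed over all sequences of inner jumps compatible with the outside.
\end{definition}

A Gibbs measure is \emph{extremal} if it is an extreme point of the set of all
Gibbs measures. It is \emph{stationary} if it is invariant under time shifts, and
\emph{reversible} if it is invariant under $t\mapsto-t$. The measures
concentrated on $\xi\equiv0$ and on $\xi\equiv1$ are called \emph{trivial}.

As usual for systems in the continuum, we need a notion of moderate behavior at
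infinity. For a positive integer $R$, put $\La_R=\{-R,\dots,R\}\times(-R,R)$ and
let $N_R$ be the number of inner jumps of $\La_R$. Put $m=\lfloor R/2\rfloor$ and
$$
D_R=\inf\sum_{j=1}^m|t_j-t_{j-1}|.
$$
The infimum is over $t_0,\dots,t_m\in[-R,R]$ such that either for each $j$ a jump
crosses bond $R-j$ at time $t_j$, or for each $j$ a jump crosses bond $-R-1+j$ at
time $t_j$.

\begin{definition}
$P$ is \emph{tempered} if
$$
\liminf_{R\to\infty}R^{-2}\,\E N_R<\infty
\qquad\text{and}\qquad
\liminf_{R\to\infty}R^{-1}D_R>0\quad\text{a.s.}
$$
\end{definition}

Thus jumps have finite density, and chains of jumps travel at finite speed. A
sufficient condition is the \emph{Ruelle bound}: for some $C$ and all $k$, the
joint intensity of jumps across any $k$ distinct bonds is at most $C^k$. Indeed,
in that case $\E N_R=O(R^2)$ and
$$
P(D_R\le\de R)\le4R\,C^{m+1}(2\de R)^m/m!,
$$
which is summable in $R$ for small $\de$.

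\subsection{Complex Fermi levels}

Let $G(\la)=(\la-H)^{-1}$ be the resolvent. The matrix $\la-H$ also has a unique
strictly lower triangular inverse $T(\la)$, meaning that $T_{xy}=0$ for $x\le y$.
Its entries are polynomials in $\la$, found from the three-term recurrence.

For $E=\mu+i\eta$ with $\eta>0$, write $\la=\mu+i\om$ and $\tau=t-s$, and set
\begin{equation}\label{eq:KE}
K_E(s,x;t,y)=\frac1{2\pi}\int_{|\om|>\eta}e^{-\la\tau}G_{xy}(\la)\,d\om
+\frac1{2\pi}\int_{|\om|<\eta}e^{-\la\tau}T_{xy}(\la)\,d\om .
\end{equation}
For $x=y$ the first integral is improper, and at $\tau=0$ we take the limit from
$\tau<0$. For the lower half-plane we set
$K_{\bar E}(s,x;t,y)=K_E(s,y;t,x)$. With $\eta=0$ and $\mu$ outside the spectrum,
\eqref{eq:KE} reduces to \eqref{eq:fermi}.

\subsection{Main results}

In Theorems \ref{thmA}--\ref{thmC} and Corollary \ref{cor} we assume Condition
\ref{cond}.

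\begin{theorem}\label{thmA}
Let $K$ be one of the kernels $K_E$, $E\in\C\setminus\R$, or one of the kernels
$K_\Pi$. There is a unique measure on histories, denoted by $P_E$ or $P_\Pi$,
such that for any distinct points $(t_i,x_i)$
\begin{equation}\label{eq:det}
P\big(\xi_{x_1}(t_1)=\dots=\xi_{x_k}(t_k)=1\big)
=\det\big[K(t_i,x_i;t_j,x_j)\big]_{i,j=1}^k .
\end{equation}
These measures are Gibbs, extremal, stationary, tempered, and pairwise distinct.
\end{theorem}

\begin{theorem}\label{thmB}
Every extremal stationary Gibbs measure is one of the measures $P_E$, $P_\Pi$.
\end{theorem}

\begin{theorem}\label{thmC}
Every tempered Gibbs measure is stationary, and it is a mixture of the measures
$P_E$, $P_\Pi$ in a unique way.
\end{theorem}

Theorem \ref{thmB} involves no growth condition, and Theorem \ref{thmC} involves
no symmetry.

The parameter $E$ can be read off from two local observables. Let $\rho_x$ be the
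probability that site $x$ is occupied. Let $J$ be the \emph{current}, that is,
the intensity of right jumps across a bond minus that of left jumps. Let
$\sigma_x$ be the spectral measure of $H$ at the basis vector $e_x$.

\begin{corollary}\label{cor}
{\rm(i)} For $P_E$ with $E=\mu+i\eta$,
\begin{equation}\label{eq:slope}
J=\frac\eta\pi,\qquad
\rho_x=\frac12+\frac1\pi\int\arctan\frac{\mu-\ell}{|\eta|}\,\sigma_x(d\ell).
\end{equation}
For each $J\ne0$ and each $\rho_0\in(0,1)$ there is exactly one extremal tempered
Gibbs measure with these values.

{\rm(ii)} The extremal tempered Gibbs measures with $J=0$ are the $P_\Pi$. They
are reversible and are determined by $\rho_0+\rho_1$. The set of possible values
of $\rho_0+\rho_1$ is the whole of $[0,2]$ if and only if $H$ has no eigenvalues.
It has Lebesgue measure zero if and only if $H$ has pure point spectrum.
\end{corollary}

So the phase diagram away from $J=0$ is the same for every environment, while the
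line $J=0$ detects Anderson localization.

Our last result allows unbounded coefficients such as \eqref{eq:z}.

\begin{theorem}\label{thmD}
Instead of Condition \ref{cond}, assume $a_x+|b_x|\le C(1+|x|)$. Then every
nontrivial Gibbs measure that is extremal, stationary, and reversible satisfies
\eqref{eq:det} with $K=K_\Pi$ for some Fermi projection $\Pi$.
\end{theorem}

\subsection{Method}

In a box, with any boundary condition, the system is determinantal, and its
kernel is a fundamental solution of the heat equation for $H$. The difficulty is
that this kernel is not symmetric. Its entries are not probabilities and may be
exponentially large, while the heat equation has a huge space of growing
solutions.

We use the fact that, for \emph{any} real determinantal kernel on a discrete set,
the product of the entries along a cycle of length $k$ is at most $3^k$ in
absolute value. This follows from an inequality of Rump \cite{Rump} in numerical
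linear algebra. The cycle bound gives a kernel in infinite volume. It also
produces a number $\mu$ for which $e^{\mu\tau}K$ is bounded in time, so that we
can take the Fourier transform in $\tau$.

At each frequency, four unknown coefficients remain. Cycles of length one
eliminate two of them. Cycles of length two eliminate a third and force the
fourth to be, up to sign, the indicator of an interval $(-\eta,\eta)$. This is
how the complex number $\mu+i\eta$ appears.

Stationarity in Theorem \ref{thmC} comes from a Mermin--Wagner argument. The
measures $P_E$ are constructed as limits of Markov chains on finite intervals in
which particles leaving at one end re-enter at the other.

\subsection{Comments}

For dimer models on doubly periodic graphs, Sheffield \cite{She} and
Kenyon--Okounkov--Sheffield \cite{KOS} classified the Gibbs measures that are
ergodic under a lattice of translations of rank two: they are determinantal and
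are indexed by the slope. Corollary \ref{cor} is a counterpart of that theorem,
in continuous time, for environments with no spatial symmetry. In such an
environment the surface tension and the spectral curve, on which those proofs
rest, are not available.

Corwin and Hammond \cite[Conjecture 3.2]{CH}, following a prediction of Okounkov
and Sheffield, conjectured that the Airy line ensemble is characterized by the
Gibbs property, extremality, and stationarity. Aggarwal and Huang \cite{AH} proved
this in a stronger form. Their theorem concerns one operator, the Airy operator
on the line. Theorem \ref{thmB} settles the analogous question on the lattice for
all operators satisfying Condition \ref{cond}. Neither result implies the other,
and the methods are unrelated.

For constant $H$, the kernels $K_E$ are the extended discrete sine kernels with
drift. Inhomogeneous extensions of the sine process were constructed from exactly
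solvable structures by Borodin--Shlosman \cite{BS} and by
Aggarwal--Borodin--Petrov--Wheeler \cite{ABPW}. For recent work on inhomogeneous
noncolliding chains and on infinite Dyson dynamics, see \cite{AN} and \cite{AL}.
To our knowledge, both the processes $P_E$ for general $H$ and the completeness
of the list are new.

The measures $P_\Pi$ describe ground states of an inhomogeneous XX chain in
imaginary time; for ground states of the homogeneous chain, see Araki--Matsui
\cite{AM}. The measures $P_E$ are not reversible and do not come from quantum
states in this way. The matrices used to construct them are variants of the
non-Hermitian operators of Hatano--Nelson \cite{HN}, whose spectra were analyzed
by Goldsheid--Khoruzhenko \cite{GK}. The argument of Section \ref{sect6} follows
Fr\"ohlich--Pfister \cite{FP}. The idea of adapting the deformation to the
configuration, so that hard constraints are respected, is due to Richthammer
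\cite{Ri}.

We do not describe the extremal Gibbs measures that are neither tempered nor
stationary, and we do not prove the Markov property of $P_E$. In Theorem
\ref{thmD} we do not claim that every Fermi projection gives an extremal measure.

\subsection{Organization of the paper}

Section \ref{sect2} collects standard facts, and Section \ref{sect3} proves the
cycle bound. In Section \ref{sect4} we construct the kernel of an extremal
stationary measure, and in Section \ref{sect5} we identify it. Section
\ref{sect6} shows that extremal tempered measures are stationary. In Section
\ref{sect7} we construct the measures and complete the proofs of Theorems
\ref{thmA}--\ref{thmC} and Corollary \ref{cor}. Theorem \ref{thmD} is proved in
Section \ref{sect8}. Condition \ref{cond} is used only in Sections \ref{sect5}
and \ref{sect7}.

\section{Generalities on Gibbs measures}\label{sect2}

\subsection{Extremal decomposition}

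We use the following general facts; see Dynkin \cite{Dyn} and Georgii
\cite[Chapter 7]{Geo}. A Gibbs measure is extremal if and only if it is trivial
on the tail $\sigma$-algebra $\mathcal T=\bigcap_R\F_{\La_R}$. Every Gibbs
measure is a unique mixture of extremal ones, namely of its conditional laws
given $\mathcal T$. If $P$ is extremal, then by backward martingale convergence
\begin{equation}\label{eq:mart}
\E[F\mid\F_{\La_R}]\to\E F,\qquad R\to\infty.
\end{equation}
This holds almost surely for $F\ge0$, and in $L^2$ for $F\in L^2$.

\subsection{Kernels}

For $|x-y|\le1$, let $(x\leftarrow y)$ denote a jump from $y$ to $x$ if $x\ne y$,
and the presence of a particle at $x$ if $x=y$. Its \emph{weight} is
$a_{\min(x,y)}$ in the first case and $1$ in the second.

We say that a measure \emph{has kernel $K$} if \eqref{eq:det} holds and, in
addition, the joint intensity of the events $(x_i\leftarrow y_i)$ at distinct
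times $t_i$ equals the product of their weights times
\begin{equation}\label{eq:mixed}
\det\big[K(t_i,x_i;t_j,y_j)\big].
\end{equation}
Intensities are densities with respect to the times of the jumps.

Write $K(s,t)$ for the matrix with entries $K(s,x;t,y)$. We call a real kernel
\emph{admissible} if the entries of $K(s,t)+\one_{t>s}$ are continuous and
\begin{equation}\label{eq:heat}
\partial_tK(s,t)=-K(s,t)H,\qquad \partial_sK(s,t)=HK(s,t)\qquad(s\ne t).
\end{equation}

\begin{lemma}\label{lem:box}
For any box and any boundary condition, the measure \eqref{eq:gibbs} has a kernel
that is admissible at all sites other than the two ends of $I$.
\end{lemma}

\begin{proof}
This is the standard free fermion computation. Let $c_x^\dagger,c_x$ be the
creation and annihilation operators on the exterior algebra of $\R^I$, and put
$\HH=\sum_{x,y\in I}H_{xy}c_x^\dagger c_y$. In the basis of configurations, the
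operators $c_x^\dagger c_y$ with $|x-y|\le1$ have entries $0$ and $1$.

Expanding the exponentials in the off-diagonal part of $\HH$ shows that the total
mass of \eqref{eq:gibbs} is, up to sign,
$$
Z=\big\langle\xi(t-),\;e^{-(t-u_k)\HH}\gamma_k\cdots
\gamma_1e^{-(u_1-s)\HH}\,\xi(s)\big\rangle .
$$
Here $u_1<\dots<u_k$ are the times at which a particle enters or leaves $I$, and
$\gamma_j$ is the corresponding creation or annihilation operator at an end of
$I$. The sign depends only on particle numbers, which are fixed by the boundary
condition. Requiring an event $(x\leftarrow y)$ amounts to inserting
$c_x^\dagger c_y$ times its weight.

Define $K(s',x;t',y)$ as follows. Insert $c_x^\dagger$ at time $s'$ and $c_y$ at
time $t'$, and divide by $Z$. Then multiply by $-1$ for each $\gamma_j$ between
the two insertions, and by a further $-1$ if $t'>s'$.

The operator $e^{-u\HH}$ fixes the vacuum, and conjugation by it preserves the
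span of the $c_x$ and the span of the $c_x^\dagger$. So all our expressions are
vacuum expectations of products of linear forms, and Wick's theorem gives
\eqref{eq:det} and \eqref{eq:mixed}. Admissibility follows from the
anticommutation relations, which give $[\HH,c_y]=-\sum_zH_{yz}c_z$ and
$[\HH,c_x^\dagger]=\sum_zH_{zx}c_z^\dagger$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $P_n$ be measures on histories in regions exhausting $\Z\times\R$, with the
Gibbs property in these regions. Suppose that their kernels converge locally
uniformly to a locally bounded kernel $K$. Then there is a Gibbs measure with
kernel $K$.
\end{lemma}

\begin{proof}
By \eqref{eq:mixed}, the jump intensities of each order are locally bounded,
uniformly in $n$. This gives tightness and convergence of moments. It also shows
that a limit point has no simultaneous jumps and no jumps at fixed times. So a
limit point is a measure on histories with kernel $K$. The law \eqref{eq:gibbs}
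depends continuously on the times $u_1<\dots<u_k$, so the Gibbs property passes
to the limit.
\end{proof}

\section{A bound on cycles}\label{sect3}

\begin{lemma}\label{lem:cycle}
Let $(\xi_p)$ be random variables with values in $\{0,1\}$. Let $K$ be a real
matrix whose principal minors are the moments $\E[\xi_{p_1}\cdots\xi_{p_k}]$.
Then for any points $p_1,\dots,p_k$, distinct or not,
$$
|K(p_1,p_2)K(p_2,p_3)\cdots K(p_k,p_1)|\le3^k .
$$
\end{lemma}

This follows from Rump's bound for the sign-real spectral radius \cite{Rump}. We
include his argument.

\begin{proof}
We may assume that the index set is finite. Put $A=2K-1$. For a diagonal matrix
$Z$ with entries $z_p\in(-1,1)$,
$$
\det(1+ZA)=\E\prod_p\big(1+z_p(2\xi_p-1)\big)>0 .
$$
Hence no vector $v$ satisfies $|(Av)_p|>|v_p|$ for all $p$. Otherwise the choice
$z_p=-v_p/(Av)_p$ would give $(1+ZA)v=0$. The same is true for every principal
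submatrix of $A$ and for its conjugates by diagonal matrices.

Let $M$ be the largest geometric mean of the numbers $|A_{pq}|$ along a cycle,
and suppose that $M>6$. Let $g_q$ be the largest product of the numbers
$|A_{pp'}|/M$ along a path ending at $q$, the empty path included. Then
$g_p|A_{pq}|g_q^{-1}\le M$. So after a diagonal conjugation, all entries are at
most $M$ in absolute value, with equality along an optimal cycle. Restrict $A$ to
that cycle and label it $1\to2\to\dots\to m\to1$. Here $m\ge2$, since
$|A_{pp}|\le1$.

Put $v_j=\pm4^{-j}$, choosing the signs successively so that $A_{i,i+1}v_{i+1}$
has the sign of $\sum_{j\le i}A_{ij}v_j$. For $i<m$ we get
$$
|(Av)_i|\ge M\Big(4^{-i-1}-\sum_{j>i+1}4^{-j}\Big)\ge\frac M6\,4^{-i}>|v_i| .
$$
Also $|(Av)_m|\ge M(\frac14-\frac1{12})>|v_m|$. This is a contradiction, so
$M\le6$.

Finally, $K=A/2$ off the diagonal, $|K(p,p)|\le1$, and every closed walk
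decomposes into cycles.
\end{proof}

\section{The kernel of an extremal stationary measure}\label{sect4}

In this section $H$ is an arbitrary Jacobi matrix. The supremum norm of a
function on $\R$ is denoted by $\|\cdot\|$.

\begin{proposition}\label{prop:kernel}
Let $P$ be a nontrivial extremal stationary Gibbs measure. Then $P$ has an
admissible kernel $K(s,t)=K(\tau)$ depending only on $\tau=t-s$. There is
$\mu\in\R$ such that every entry of $L(\tau)=e^{\mu\tau}K(\tau)$ is bounded and
\begin{equation}\label{eq:product}
\|L_{xy}\|\cdot\|L_{yx}\|\le9,\qquad x,y\in\Z .
\end{equation}
Moreover,
\begin{equation}\label{eq:mixing}
\lim_{\tau\to+\infty}L_{xy}(\tau)L_{x'y'}(-\tau)=0,\qquad x,y,x',y'\in\{0,1\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $P_n$ be the conditional law in $\La_n$ given a fixed history outside. By
\eqref{eq:mart}, we can choose this history so that $\int F\,dP_n\to\E F$ for any
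prescribed countable family of nonnegative functions $F$. We include the
indicators of the events $B_t$ defined below. We also include all products of
occupation variables at rational times and of numbers of jumps of a given type in
rational intervals. Let $K_n$ be the kernel of $P_n$.

\emph{Step 1: lower bounds at equal times.} Fix $x$. Since $P$ is extremal,
stationary, and nontrivial, the configuration at a given time is nonconstant with
positive probability. Hence there are an interval $I\ni x,x+1$ and $\de>0$ such
that, with positive probability, $I$ contains a particle and a hole at time
$-\de$, and no particle enters or leaves $I$ during $[-\de,\de]$. Resampling in
$I\times(-\de,\de)$ shows that $P(\xi_x(0)\ne\xi_{x+1}(0))>0$.

For rational $t$, let $B_t$ be the event that $\xi_x(t)\ne\xi_{x+1}(t)$ and no
jump crosses bonds $x\pm1$ during $[t,t+\de]$. For small $\de$, its probability
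is positive and independent of $t$. On $B_t$, the history in
$\{x,x+1\}\times(t,t+\de)$ is a bridge of a two-state chain. In the middle third
of the time interval, such a bridge has both occupation probabilities and both
jump intensities bounded below. Therefore there is $c_x>0$ such that, for $t$ in
any compact set and $n$ large,
\begin{equation}\label{eq:lower}
\begin{gathered}
K_n(t,x;t,x\pm1)\ge c_x,\qquad K_n(t,x\pm1;t,x)\ge c_x,\\
c_x\le K_n(t,x;t,x)\le1-c_x .
\end{gathered}
\end{equation}

\emph{Step 2: compactness.} Fix $p=(s,x)$. For $t>s$ put $f(t)=K_n(p;t,x)$ and
$g(t)=K_n(t,x;p)$. By \eqref{eq:lower}, $|f(s+)|$ and $|g(s+)|$ are at least
$c_x$. Apply Lemma \ref{lem:cycle} to the triangle with vertices $p$,
$(t,x\pm1)$, $(t,x)$, in both orientations. This gives
$$
|K_n(p;t,x\pm1)|\le\frac{27}{c_x|g(t)|},\qquad
|K_n(t,x\pm1;p)|\le\frac{27}{c_x|f(t)|}.
$$
By \eqref{eq:heat},
$$
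|f'|\le C_x(|f|+|g|^{-1}),\qquad |g'|\le C_x(|g|+|f|^{-1}).
$$
So $|f|,|g|\ge c_x/2$ for $t-s\le\de_x$, where $\de_x>0$ depends only on $x$.

Call an ordered pair of points a \emph{short step} if they are neighboring sites
at the same time, or the same site $x$ at times differing by at most $\de_x$. We
have shown that $|K_n|$ is bounded below on short steps. Any pair $(p,q)$ can be
completed to a cycle by short steps from $q$ to $p$. By Lemma \ref{lem:cycle},
the kernels $K_n$ are therefore locally uniformly bounded. By \eqref{eq:heat} and
the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to an
admissible kernel $K$. By the choice of $P_n$, it is a kernel of $P$.

\emph{Step 3: the kernel is stationary.} We use the following algebraic fact; see
Lin--Sturmfels \cite{LS}. If all principal minors of a square matrix are given,
then each cycle product can take only finitely many values.

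Here is the reason. The cycle products generate the algebra of invariants of
diagonal conjugation. If all principal minors of a complex matrix vanish, then so
do all cycle products, because a shortest cycle with nonzero product would give
the only nonzero term of a minor. By Hilbert's theorem on the null cone, the
algebra of invariants is a finite module over the subalgebra generated by the
minors.

Put $K^\theta(s,t)=K(s+\theta,t+\theta)$. The principal minors of $K^\theta$ do
not depend on $\theta$. Its cycle products are continuous in $\theta$, so they do
not depend on $\theta$ either. Since short steps connect all points, it follows
that
$$
K^\theta(p,q)=\gamma(p)^{-1}K(p,q)\gamma(q).
$$
Here $\gamma(q)$ is the ratio of the products of $K^\theta$ and of $K$ along any
chain of short steps from a base point to $q$.

The entries $K(t,x;t,x\pm1)$ are proportional to jump intensities, so they do not
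depend on $t$. Hence $\gamma$ is a function of time only. It is differentiable,
as one sees on short steps. Both $K$ and $K^\theta$ satisfy \eqref{eq:heat}, which
forces $\gamma'=0$. Thus $K^\theta=K$.

\emph{Step 4: the number $\mu$.} Consider a sequence $x_0,x_1,\dots,x_k=x_0$ of
sites together with real numbers $\tau_1,\dots,\tau_k$. Define its weight and its
duration by
$$
W=\prod_{i=1}^k\frac{|K_{x_{i-1}x_i}(\tau_i)|}3,\qquad S=\sum_{i=1}^k\tau_i .
$$
If $S=0$, then $W\le1$ by Lemma \ref{lem:cycle}.

Take two such sequences with $S_1>0>S_2$. Repeat the first one
$\lfloor n/S_1\rfloor$ times and the second one $\lfloor n/|S_2|\rfloor$ times.
The two resulting paths in space-time can be joined into a closed walk by a
bounded number of short steps. Applying Lemma \ref{lem:cycle} and letting
$n\to\infty$, we get
$$
\frac{\log W_2}{|S_2|}\le-\frac{\log W_1}{S_1}.
$$
Short steps provide sequences of positive weight with either sign of $S$. So
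there is a real $\mu$ separating all values of the left-hand side from all values
of the right-hand side. Then $We^{\mu S}\le1$ for every sequence. For $k=2$ this
says that $|L_{xy}(\tau)L_{yx}(\tau')|\le9$ for all $\tau,\tau'$.

By \eqref{eq:heat}, the $k$th derivative of $K$ has a jump $-(-H)^k$ at $\tau=0$.
Since $(H^{|x-y|})_{xy}\ne0$,
\begin{equation}\label{eq:kink}
\text{no entry of $L$ is smooth at $\tau=0$.}
\end{equation}
In particular, no entry vanishes identically. So all entries are bounded, and
\eqref{eq:product} holds.

\emph{Step 5: mixing.} By \eqref{eq:mixed}, the product in \eqref{eq:mixing} is a
nonzero constant times the covariance density of the event $(x\leftarrow y')$ at
time $0$ and the event $(x'\leftarrow y)$ at time $\tau$. By \eqref{eq:mart} in
$L^2$, it tends to zero after smoothing in both times. It is also Lipschitz for
$\tau>0$, by \eqref{eq:heat} and Step 4. This proves \eqref{eq:mixing}.
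\end{proof}

\section{Identification of the kernel}\label{sect5}

We now assume Condition \ref{cond}.

\subsection{Weyl solutions}

Fix $\mu\in\R$, put $M=|\mu|+\|H\|$, and write $\la=\mu+i\om$. We regard
functions of $\la$ as functions of $\om$. For $\om\ne0$, let $u_\pm$ be the
solutions of $Hu=\la u$ that are square summable at $\pm\infty$, normalized by
$u_+(0)=1$ and $u_-(0)=G_{00}$. They form a basis of solutions, smooth in $\om$,
and
\begin{equation}\label{eq:weyl}
G_{xy}=u_-(x)u_+(y)\quad(x\le y),\qquad
T_{xy}=G_{xy}-u_-(x)u_+(y)\quad(x,y\in\Z).
\end{equation}

Let $\chi_{[x,y]}$ be the characteristic polynomial of the restriction of $H$ to
$\{x,\dots,y\}$. Its roots lie in $[-\|H\|,\|H\|]$. Any polynomial $\chi$ of
degree $k$ with roots in this interval satisfies
\begin{equation}\label{eq:poly}
|\chi(\mu+i\om)|\le\Big(\frac{M^2+\om^2}{M^2+\om'^2}\Big)^{k/2}
|\chi(\mu+i\om')|,\qquad|\om|\le|\om'| .
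\end{equation}

\begin{lemma}\label{lem:weyl}
Fix $\eps>0$. Uniformly in $x,y$ and in $\eps\le|\om|\le|\om'|$, we have
$|G_{xx}|\asymp|\om|^{-1}$, $|G_{x,x+1}|\asymp|\om|^{-2}$,
$|\partial_\om\log G_{xy}|\le C(1+|x-y|)$, and
\begin{equation}\label{eq:ratio}
\frac{|G_{xy}(\om')|}{|G_{xy}(\om)|}
\le C\,\frac{|\om|}{|\om'|}\Big(\frac{M^2+\om^2}{M^2+\om'^2}\Big)^{|x-y|/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G^x$ be the resolvent of the restriction of $H$ to $\{x,x+1,\dots\}$. Every
diagonal entry of $G$ or $G^x$ is the Stieltjes transform of a probability
measure on $[-\|H\|,\|H\|]$. So it has modulus $\asymp|\om|^{-1}$ and bounded
logarithmic derivative.

For $x\le y$ we have the two standard formulas
$$
G_{xy}=\pm\,G_{xx}\prod_{z=x+1}^ya_{z-1}G^z_{zz}
=\pm\,\frac{G_{xx}\,G^x_{yy}}{G^x_{xx}}\cdot
\frac{a_x\cdots a_{y-1}}{\chi_{[x,y-1]}} .
$$
The first one follows from $u_+(z)/u_+(z-1)=-a_{z-1}G^z_{zz}$. For the second,
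note that $G_{xy}/G_{xx}=G^x_{xy}/G^x_{xx}$ and $G^x_{xy}/G^x_{yy}=u(x)/u(y)$,
where $u$ is a solution vanishing at $x-1$.

The first formula gives the bounds on $G_{x,x+1}$ and on the logarithmic
derivative. The second, together with \eqref{eq:poly}, gives \eqref{eq:ratio}.
\end{proof}

Since $|G_{xy}(\om)|\le|\om|^{-1}$, the lemma has the following consequence. As
$n\to+\infty$, uniformly on compact subsets of $\R\setminus\{0\}$,
\begin{equation}\label{eq:decay}
|u_+(n)|\asymp|u_-(n)|^{-1}\asymp|G_{0n}|=O(e^{-cn}),\qquad
\partial_\om\log u_\pm(n)=O(n).
\end{equation}
The same holds at $-\infty$ with $u_+$ and $u_-$ interchanged.

\subsection{Fourier transform in time}

\begin{proposition}\label{prop:ident}
The kernel of Proposition \ref{prop:kernel} is one of the kernels $K_E$, $K_\Pi$.
\end{proposition}

\begin{proof}
Let $\widehat L(\om)=\int e^{i\om\tau}L(\tau)\,d\tau$, in the sense of tempered
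distributions. For test functions $\varphi$ supported in a fixed compact set, the
$L^1$ norm of the Fourier transform of $\varphi$ is at most $C\|\varphi\|_{C^1}$.
Hence
\begin{equation}\label{eq:test}
|\langle\widehat L_{xy},\varphi\rangle|\le C\,\|L_{xy}\|\,\|\varphi\|_{C^1}.
\end{equation}

Admissibility gives $(\la-H)\widehat L=\widehat L(\la-H)=1$. So on
$\R\setminus\{0\}$ the difference $\widehat L-G$ solves the homogeneous recurrence
in both indices, and
\begin{multline}\label{eq:four}
\widehat L_{xy}=G_{xy}+\alpha\,u_-(x)u_-(y)+\beta\,u_+(x)u_+(y)\\
+p\,u_-(x)u_+(y)+q\,u_+(x)u_-(y).
\end{multline}
Here $\alpha,\beta,p,q$ are distributions on $\R\setminus\{0\}$. They are
combinations, with smooth coefficients, of the four entries of $\widehat L-G$
with indices in $\{0,1\}$. By \eqref{eq:test} they have order at most one. In
Steps 1--3, test functions are supported in compact subsets of
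$\R\setminus\{0\}$.

\emph{Step 1: $\alpha=\beta=0$.} By \eqref{eq:decay} and \eqref{eq:four},
$$
\langle\widehat L_{nn},\varphi\,u_-(n)^{-2}\rangle\to\langle\alpha,\varphi\rangle,
\qquad n\to+\infty .
$$
On the other hand, $\|L_{nn}\|\le3$, so the left-hand side tends to zero by
\eqref{eq:test}. Thus $\alpha=0$. Letting $n\to-\infty$ gives $\beta=0$ in the
same way. For $n\ge0$ we now have
\begin{equation}\label{eq:two}
\begin{aligned}
\widehat L_{0n}&=(1+p)\,G_{0n}+q\,u_-(n),\\
\widehat L_{n0}&=(1+q)\,G_{0n}+p\,u_-(n).
\end{aligned}
\end{equation}

\emph{Step 2: $p=0$ or $q=0$.} Let $U$ be a compact neighborhood of a point of
$\supp p$. Choose $\varphi$ supported in $U$ with $\langle p,\varphi\rangle\ne0$.
Then $\langle\widehat L_{n0},\varphi/u_-(n)\rangle\to\langle p,\varphi\rangle$.
By \eqref{eq:test}, for large $n$,
\begin{equation}\label{eq:big}
\|L_{n0}\|\ge\frac c{n\max_U|G_{0n}|}.
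\end{equation}
So $p\ne0$ implies $\|L_{n0}\|\to\infty$. Similarly, $q\ne0$ implies
$\|L_{0n}\|\to\infty$. By \eqref{eq:product}, these cannot both happen.
Transposition interchanges $p$ and $q$, and it interchanges $K_E$ and
$K_{\bar E}$. We may therefore assume that $q=0$.

\emph{Step 3: the form of $p$.} Let $U'$ be a compact neighborhood of a point of
$\supp(1+p)$. Testing the first line of \eqref{eq:two} against $\varphi/G_{0n}$,
we get
\begin{equation}\label{eq:small}
\|L_{0n}\|\ge\frac cn\min_{U'}|G_{0n}| .
\end{equation}
Suppose that $\om_1\in\supp p$, $\om_2\in\supp(1+p)$, and $|\om_2|<|\om_1|$. Take
small neighborhoods $U\ni\om_1$ and $U'\ni\om_2$. By \eqref{eq:ratio}, the product
of the right-hand sides of \eqref{eq:big} and \eqref{eq:small} grows
exponentially. This contradicts \eqref{eq:product}.

Put $\eta=\sup\{|\om|:\om\in\supp p\}$, with $\eta=0$ if $p=0$. We have shown that
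$p=-1$ for $0<|\om|<\eta$, and $p=0$ for $|\om|>\eta$. If $\eta$ were infinite,
then $\widehat L_{01}$ would be supported at the origin, contrary to
\eqref{eq:kink}. So $\eta<\infty$. By \eqref{eq:weyl},
$$
\widehat L=T\quad\text{for }0<|\om|<\eta,\qquad
\widehat L=G\quad\text{for }|\om|>\eta .
$$

\emph{Step 4: the frequencies $0$ and $\pm\eta$.} If $\eta>0$, let
$K^0=K_{\mu+i\eta}$. If $\eta=0$, let $K^0=K_\Pi$ with
$\Pi=\one_{(-\infty,\mu)}(H)$. Put $L^0=e^{\mu\tau}K^0$ and $\Delta=L-L^0$.

The entries of $\Delta$ are bounded, and their Fourier transforms are supported in
$\{0,\pm\eta\}$. So they are trigonometric polynomials with these frequencies.
Moreover, $\partial_\tau\Delta=(\mu-H)\Delta=\Delta(\mu-H)$. Hence $\Delta$ is
determined by its four entries with indices in $\{0,1\}$.

If $\eta>0$, then $L^0(\tau)\to0$ as $\tau\to\pm\infty$, by the Riemann--Lebesgue
lemma. By \eqref{eq:mixing}, the trigonometric polynomial
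$\Delta_{xy}(\tau)\Delta_{xy}(-\tau)$ tends to zero for $x,y\in\{0,1\}$. Therefore
$\Delta=0$.

If $\eta=0$, then $\Delta$ is constant. Let $\Pi_0$ be the projection on
$\ker(H-\mu)$. Then $L^0(+\infty)=-\Pi_0$ and $L^0(-\infty)=0$. So
\eqref{eq:mixing} reads
$$
(\Delta-\Pi_0)_{xy}\,\Delta_{x'y'}=0,\qquad x,y,x',y'\in\{0,1\}.
$$
Therefore $\Delta=0$ or $\Delta=\Pi_0$. These two cases are the two Fermi
projections with Fermi level $\mu$.
\end{proof}

\section{Tempered measures are stationary}\label{sect6}

\begin{proposition}\label{prop:MW}
For any Jacobi matrix, every extremal tempered Gibbs measure $P$ is stationary.
\end{proposition}

\begin{proof}
The variable $\liminf D_R/R$ is tail measurable. So there is $\de\in(0,\frac12)$
such that the events $A_R=\{D_R>\de R\}$ have probability tending to one. We let
$R\to\infty$ along a sequence on which $\E N_R=O(R^2)$.

\emph{Step 1: a vector field.} Condition on $\F_{\La_R}$ and, for each site of the
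box, on the ordered list of the types of the jumps that involve this site. The
times $\mathbf t=(t_1,\dots,t_{N_R})$ of the inner jumps then range over a convex
polytope $\mathcal O$. It is defined by the inequalities $|t_i|<R$ and by the
order of the jumps at each site. The density of $\mathbf t$ is proportional to
$e^{-U}$, where $U$, the integral in \eqref{eq:gibbs}, is an affine function.

Call two jumps \emph{linked} if they involve a common site. Call a jump into or
out of the box a \emph{boundary jump}. For an inner jump $i$, put
$$
d_i=\min\Big(\sum_{j=1}^k|t_{i_j}-t_{i_{j-1}}|+e(i_k)\Big).
$$
The minimum is over chains $i=i_0,i_1,\dots,i_k$, $k\ge0$, of distinct inner or
boundary jumps in which consecutive jumps are linked. Here $e(j)=0$ for a boundary
jump, and $e(j)=R-|t_j|$ for an inner one. Define a vector field on $\mathcal O$
by
$$
v_i=\min\big(1,\,d_i/(\de R)\big).
$$

This field is Lipschitz. For linked jumps we have
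$|v_i-v_j|\le|t_i-t_j|/(\de R)$, where we put $v_j=0$ for a boundary jump. Also
$v_i\le(R-|t_i|)/(\de R)$. So for small $\eps$ the map
$\mathbf t\mapsto\mathbf t+\eps v$ is bi-Lipschitz, sends $\mathcal O$ into itself,
and sends $\partial\mathcal O$ into itself. By invariance of domain it maps
$\mathcal O$ onto $\mathcal O$.

Let $Dv$ be the Jacobian matrix of $v$. At almost every point, $\nabla d_i$ is the
gradient of the length of an optimal chain. Hence $|\partial_id_i|=1$, and for
$j\ne i$ the derivative $\partial_jd_i$ vanishes unless $d_j<d_i$. So $Dv$ is
triangular in a suitable ordering, and
\begin{equation}\label{eq:trace}
\tr(Dv)^2\le N_R/(\de R)^2 .
\end{equation}

\emph{Step 2: change of variables.} For a Lipschitz function $F$ on $\mathcal O$,
$$
\int_{\mathcal O}F(\mathbf t+\eps v)\det(1+\eps Dv)\,
e^{-U-\eps v\cdot\nabla U}\,d\mathbf t=\int_{\mathcal O}Fe^{-U}d\mathbf t .
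$$
Put $W_R=\tr Dv-v\cdot\nabla U$. Expand this identity to first order in $\eps$,
and for $F=1$ to second order. Then average over the conditioning. We get
\begin{equation}\label{eq:parts}
\E[v\cdot\nabla F]=-\E[FW_R],\qquad\E W_R=0,\qquad\E W_R^2=\E\tr(Dv)^2 .
\end{equation}
By \eqref{eq:trace}, the variables $W_R$ are bounded in $L^2$.

We apply \eqref{eq:parts} to the functions
$$
F=\exp\Big(-\sum_{\text{jumps}}f(\text{type},\text{time})
-\sum_x\int g(x,t)\xi_x(t)\,dt\Big),
$$
where $f,g\ge0$ are compactly supported and smooth in time. These functions
separate measures on histories, and their class is invariant under time shifts.
Let $\dot F$ be the derivative of $F$ under a time shift of the history. It
suffices to prove that $\E\dot F=0$.

\emph{Step 3: the limit $R\to\infty$.} Fix $k$ so that $\La_{k-1}$ contains the
supports of $f$ and $g$, and let $R>2k+2$. On $A_R$, every inner jump $i$ of
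$\La_k$ has $d_i>\de R$. This has two consequences.

First, $v\cdot\nabla F=\dot F$ on $A_R$. Both sides are bounded by $CN_k$, which
is integrable. Therefore
$$
\E\dot F=-\lim_R\E[(F-\E F)W_R].
$$

Second, $W_R\one_{A_R}$ is $\F_{\La_k}$-measurable. Indeed, $A_R\in\F_{\La_k}$. On
$A_R$, chains through inner jumps of $\La_k$ are too long to affect $v$. These
jumps themselves have $v_i=1$, so each of them contributes
$b_{\text{arrival}}-b_{\text{departure}}$ to $W_R$. The sum of these contributions
depends only on the net numbers of jumps across the bonds of $\La_k$, and these
numbers are $\F_{\La_k}$-measurable.

Since $W_R$ is bounded in $L^2$ and $P(A_R)\to1$, we obtain
$$
|\E\dot F|\le C\,\big\|\E[F\mid\F_{\La_k}]-\E F\big\|_{L^2},
$$
with $C$ independent of $k$. By \eqref{eq:mart}, the right-hand side tends to zero
as $k\to\infty$.
\end{proof}

\section{Construction of the processes}\label{sect7}

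We again assume Condition \ref{cond}. Let $H_n$ be the restriction of $H$ to
$\{-n,\dots,n\}$. Let $G^{(n)}$ be its resolvent and $\chi_n=\det(\la-H_n)$.

\begin{proposition}\label{prop:exist}
Each of the kernels $K_\Pi$, $K_E$ is the kernel of a stationary Gibbs measure
satisfying the Ruelle bound.
\end{proposition}

\subsection{Finite systems}

For real $\varkappa$, consider
$$
\HH=\sum_{x,y=-n}^nH_{xy}c_x^\dagger c_y-\varkappa\,c_{-n}^\dagger c_n,
\qquad A=H_n-\varkappa\,e_ne_{-n}^\tp .
$$
Suppose that $A$ has no eigenvalue on the line $\operatorname{Re}\la=\mu$. Let $N$
be the number of its eigenvalues to the left of this line, and let $\Pi_A$ be the
corresponding Riesz projection. On $N$-particle configurations, the nonzero
entries of $c_{-n}^\dagger c_n$ equal $(-1)^{N-1}$. Suppose that
\begin{equation}\label{eq:sign}
(-1)^{N-1}\varkappa\ge0 .
\end{equation}

Then $-\HH$ is irreducible on $N$-particle configurations and has nonnegative
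off-diagonal entries. Its Doob transform by the Perron--Frobenius eigenvector
generates a Markov chain. The stationary version of this chain has the Gibbs
property in all boxes not containing the sites $\pm n$.

The Perron--Frobenius eigenvalue of $\HH$ is the one with the smallest real part.
So it is the sum of the $N$ eigenvalues of $A$ to the left of the line, and its
right and left eigenvectors are the top exterior powers of the corresponding
invariant subspaces. By Wick's theorem, the stationary chain has kernel
\begin{equation}\label{eq:ring}
K_n(\tau)=e^{-\tau A}(\Pi_A-\one_{\tau>0})
=\frac1{2\pi}\int e^{-\la\tau}(\la-A)^{-1}d\om,\qquad\la=\mu+i\om .
\end{equation}

\subsection{Real Fermi levels}

Take $\varkappa=0$, and let $\mu$ be an eigenvalue of none of the matrices $H$,
$H_n$. Since $H_n\to H$ strongly, \eqref{eq:ring} converges to $K_\Pi$, and Lemma
\ref{lem:limit} applies.

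A joint intensity of jumps is the product of the weights $a_x$ and of a matrix
element, in the normalized ground state, of a product of contractions. These
contractions are the operators $c_x^\dagger c_y$ and $e^{-u(\HH-E_0)}$, where $E_0$
is the lowest eigenvalue on $N$ particles. So the Ruelle bound holds with
$C=2\sup a_x$.

Every Fermi projection is a monotone limit of projections of the kind just
treated. A second application of Lemma \ref{lem:limit} proves Proposition
\ref{prop:exist} for all $K_\Pi$.

\subsection{Nonreal Fermi levels}

Time reversal transposes the kernel, so we may assume that $E=\mu+i\eta$ with
$\eta>0$. Put
$$
w(\la)=\varkappa\,G^{(n)}_{-n,n}(\la)
=\frac{\varkappa\,a_{-n}\cdots a_{n-1}}{\chi_n(\la)} .
$$
As in \eqref{eq:weyl}, we have
$G^{(n)}_{x,n}G^{(n)}_{-n,y}=G^{(n)}_{-n,n}\,(G^{(n)}_{xy}-T_{xy})$. The formulas
for a perturbation of rank one therefore give
\begin{equation}\label{eq:rankone}
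\det(\la-A)=\chi_n\cdot(1+w),\qquad(\la-A)^{-1}=\frac{G^{(n)}+wT}{1+w}.
\end{equation}

Choose the real number $\varkappa$ so that $|w(E)|=1$ and
$\operatorname{Re}w(E)\ge0$. By \eqref{eq:poly}, $|w|$ is strictly decreasing in
$|\om|$. As $n\to\infty$, it tends to $\infty$ for $|\om|<\eta$ and to $0$ for
$|\om|>\eta$.

Near $\om=\eta$ we have $\partial_\om\log|w|\le-cn$ and
$|\partial_\om\log w|\le Cn$. So at each $\om$, either $|\arg w|\le3\pi/4$, or
$\big|\log|w|\big|$ exceeds a positive constant. It follows that
\begin{equation}\label{eq:away}
|1+w|\ge c\max(1,|w|)
\end{equation}
on the whole line, uniformly in $n$. In particular, $A$ has no eigenvalue on the
line.

We check \eqref{eq:sign}. The sign of $\det(\mu-A)$ is $(-1)^{2n+1-N}$. On the
other hand,
$$
\det(\mu-A)=\chi_n(\mu)+\varkappa\,a_{-n}\cdots a_{n-1},
$$
and the second term has absolute value $|\chi_n(E)|>|\chi_n(\mu)|$. So the sign of
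$\varkappa$ is $(-1)^{N-1}$, as required.

Next, fix $x,y$. By \eqref{eq:rankone}, the entry $(\la-A)^{-1}_{xy}$ converges to
$G_{xy}$ for $|\om|>\eta$, and to $T_{xy}$ for $0<|\om|<\eta$. We claim that the
difference tends to zero in $L^1(d\om)$.

For $|\om|>\eta$ this follows by dominated convergence from \eqref{eq:poly},
\eqref{eq:away}, and the bound $G^{(n)}_{xy}-G_{xy}=O(\om^{-2})$. For $|\om|<\eta$
it suffices to bound $G^{(n)}_{xy}/w$. The cofactor $\chi_nG^{(n)}_{xy}$ is a
constant times a product of two characteristic polynomials, and $\chi_nw$ is
constant. So \eqref{eq:poly} gives
$$
|G^{(n)}_{xy}/w|\le|G^{(n)}_{xy}(E)|\le1/\eta .
$$
Thus \eqref{eq:ring} converges to $K_E$ locally uniformly, and Lemma
\ref{lem:limit} provides the measure $P_E$.

It remains to prove the Ruelle bound. From now on $u_\pm$ are evaluated at $E$.
We claim that
\begin{equation}\label{eq:offdiag}
|e^{\mu\tau}K_E(\tau)_{xy}|\le C\,\frac{|u_-(x)u_+(y)|}{1+|x-y|}.
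\end{equation}
For $x=y$ this is clear. For $x\ne y$, \eqref{eq:ratio} gives
$$
\int_{|\om|>\eta}|G_{xy}|\,d\om\le C\,\frac{|G_{xy}(E)|}{|x-y|}.
$$
For $x>y$, the polynomial $T_{xy}$ is proportional to $\chi_{[y+1,x-1]}$, so
\eqref{eq:poly} gives
$$
\int_{|\om|<\eta}|T_{xy}|\,d\om\le C\,\frac{|T_{xy}(E)|}{|x-y|}.
$$
Both $|G_{xy}(E)|$ and $|T_{xy}(E)|$ are at most $C|u_-(x)u_+(y)|$. For $x\le y$
this is \eqref{eq:weyl}. For $x>y$ it follows from \eqref{eq:weyl} together with
$|G_{xy}|\le1/\eta$ and $|G_{xy}\,u_-(x)u_+(y)|=|G_{xx}G_{yy}|\asymp1$. This
proves \eqref{eq:offdiag}.

Consider the determinant \eqref{eq:mixed} for jumps across $k$ distinct bonds. The
factors $e^{\mu\tau}$ do not affect it. Divide row $i$ by $u_-(x_i)$ and column $j$
by $u_+(y_j)$. By \eqref{eq:offdiag}, every row of the resulting matrix has
Euclidean norm at most $C$. By Lemma \ref{lem:weyl}, $|u_-(x_i)u_+(y_i)|\le C$.
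Hadamard's inequality now gives the Ruelle bound. This completes the proof of
Proposition \ref{prop:exist}.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thmB} and \ref{thmC}]
The probabilities \eqref{eq:det} determine a measure on histories. The two trivial
measures are the $P_\Pi$ with $\Pi=0$ and $\Pi=1$. So Theorem \ref{thmB} follows
from Propositions \ref{prop:kernel} and \ref{prop:ident}.

Let $P$ be a tempered Gibbs measure. Almost all of its extremal components are
tempered: the condition on $D_R$ is an almost sure one, and the condition on $N_R$
is inherited by Fatou's lemma. These components are stationary by Proposition
\ref{prop:MW}, so Theorem \ref{thmB} applies to them. This proves Theorem
\ref{thmC}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} and Corollary \ref{cor}]
Let $P$ be one of the measures $P_E$, $P_\Pi$. By Proposition \ref{prop:exist}, it
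is a stationary tempered Gibbs measure.

The entries of $e^{\mu\tau}K(\tau)$ are bounded, and they all tend to zero in at
least one of the two directions $\tau\to\pm\infty$. So the determinant
\eqref{eq:det} factorizes in the limit when two groups of points move apart in
time. Hence $P$ is mixing under time shifts.

As we have just seen, the extremal components of $P$ are stationary. So for bounded
$F$, the conditional expectation $\E[F\mid\mathcal T]$ does not change when $F$ is
replaced by a time average. By the ergodic theorem it equals $\E F$. Thus $P$ is
extremal.

By \eqref{eq:mixed}, $J=a_x\big(K_{x+1,x}(0)-K_{x,x+1}(0)\big)$. For $K_\Pi$ this
vanishes, and $P_\Pi$ is reversible because $K_\Pi(\tau)$ is a symmetric matrix.
For $K_E$ it equals $\eta/\pi$, because $G$ is symmetric and $a_xT_{x+1,x}=1$.
Substituting $G_{xx}=\int(\la-\ell)^{-1}\sigma_x(d\ell)$ into \eqref{eq:KE} gives
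the second formula in \eqref{eq:slope}. For fixed $\eta\ne0$, that expression is
an increasing bijection from $\mu\in\R$ onto $(0,1)$.

For $P_\Pi$, the number $\rho_0+\rho_1$ is the mass of the corresponding half-line
under $\sigma_0+\sigma_1$. The pair $e_0,e_1$ is cyclic for $H$, so this number
determines $\Pi$. The values in $[0,2]$ that are omitted form disjoint open
intervals, one for each atom of $\sigma_0+\sigma_1$, with length equal to the mass
of the atom. This proves the corollary and shows that all our measures are
distinct.
\end{proof}

\section{Jacobi matrices of linear growth}\label{sect8}

\begin{proof}[Proof of Theorem \ref{thmD}]
Since $\sum1/a_x$ diverges at both ends, Carleman's criterion shows that $H$ is
essentially self-adjoint on finitely supported vectors and that its eigenvalues are
simple. Let $K$, $L$, and $\mu$ be given by Proposition \ref{prop:kernel}.

\emph{Step 1: symmetry near $\tau=0$.} Time reversal turns the event
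$(x\leftarrow y)$ into $(y\leftarrow x)$. So reversibility and \eqref{eq:mixed} give
$$
K_{xy}(\tau)K_{x'y'}(-\tau)=K_{yx}(\tau)K_{y'x'}(-\tau),
\qquad x,y,x',y'\in\{0,1\}.
$$
In particular, $K_{01}(\tau)=K_{10}(\tau)$ whenever $K_{00}(-\tau)\ne0$.

If $K_{01}=K_{10}$ on an open interval, then $K=K^\tp$ on it. Indeed, $K-K^\tp$
satisfies \eqref{eq:heat}, so it is determined by its four entries with indices in
$\{0,1\}$.

Let $(-\tau_*,\tau_*)$ be the largest interval of this form on which $K$ is
symmetric. By \eqref{eq:lower}, $K_{00}(0\pm)\ne0$, so $\tau_*>0$.

\emph{Step 2: analyticity.} For $|\tau|<\tau_*$, symmetry and \eqref{eq:product}
give $|L_{xy}(\tau)|\le3$. The growth condition gives
$\sum_z|(H^k)_{zy}|\le C_y^k\,k!$. By \eqref{eq:heat},
\begin{equation}\label{eq:analytic}
|\partial_\tau^kK_{xy}(\tau)|\le3e^{-\mu\tau}C_y^k\,k!,\qquad0<|\tau|<\tau_* .
\end{equation}
So $K$ is real analytic on each side of the origin, up to and including the
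origin.

\emph{Step 3: spectral representation.} The matrix $Q=K(0)$ is symmetric, and the
principal minors of $Q$ and of $1-Q$ are probabilities. Hence $0\le Q\le1$ as an
operator on $\ell^2(\Z)$. By \eqref{eq:heat}, $HQ=QH$ as matrices. By essential
self-adjointness, $Q$ commutes with the spectral projections of $H$.

Define positive measures on $\R$ by
$$
\sigma_x^-(B)=\langle e_x,Q\one_B(H)e_x\rangle,\qquad
\sigma_x^+(B)=\langle e_x,(1-Q)\one_B(H)e_x\rangle .
$$
Up to signs, their moments are the derivatives of $K_{xx}$ at $0-$ and at $0+$. By
\eqref{eq:analytic}, for small $|\tau|$,
\begin{equation}\label{eq:laplace}
K_{xx}(\tau)=
\begin{cases}
\phantom{-}\int e^{-\tau\ell}\,\sigma_x^-(d\ell),&\tau\le0,\\
-\int e^{-\tau\ell}\,\sigma_x^+(d\ell),&\tau>0 .
\end{cases}
\end{equation}
The Laplace transform of a positive measure is singular at each finite end of its
interval of convergence. So \eqref{eq:laplace} holds for all $|\tau|<\tau_*$.

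If $\tau_*$ were finite, then \eqref{eq:laplace} and Fatou's lemma would give
$K_{00}(\pm\tau_*)\ne0$. By Step 1, the interval of symmetry could then be
enlarged. Thus $\tau_*=\infty$.

\emph{Step 4: the Fermi level.} The bound $|K_{xx}(\tau)|\le3e^{-\mu\tau}$ now
shows that, for every $x$, the measure $\sigma_x^-$ is supported in
$(-\infty,\mu]$ and $\sigma_x^+$ is supported in $[\mu,\infty)$. Therefore
$$
Q=\one_{(-\infty,\mu)}(H)+\theta\,\Pi_0,
$$
where $\theta\in[0,1]$ and $\Pi_0$ is the projection on $\ker(H-\mu)$. If
$\Pi_0\ne0$, then $(\Pi_0)_{xx}\ne0$ for $x=0$ or $x=1$, and \eqref{eq:mixing}
gives $\theta(1-\theta)=0$. So $Q$ is a Fermi projection.

Finally, $K$ and $K_Q$ both satisfy \eqref{eq:analytic}, and they have the same
one-sided derivatives of all orders at $\tau=0$. Hence $K=K_Q$.
\end{proof}

\end{document}
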